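# Fourier transformation for non-commutative algebraic groups

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $G$ be an algebraic group over an algebraically closed field $k$ of characteristic zero, let $\mathfrak g$ be its Lie algebra, and let $D(G)$ be the derived category of $\mathcal D$-modules on $G$, with its convolution product. When $G$ is commutative and connected, Laumon [La] integrates a $\mathcal D$-module against all multiplicative connections of rank one. This identifies $D(G)$ with the quasi-coherent sheaves on a dual object $G^\natural$ (see also [Ri]).

We consider the same problem without commutativity. What is the dual of $G$, which integrals determine a $\mathcal D$-module, and what does convolution become? For a finite group the answer is the decomposition of the group algebra into matrix algebras. For an algebraic group, the question includes the classification of the categories on which $G$ acts.

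We give an answer for all connected solvable affine groups, and we reduce the case of an arbitrary group to that of groups with trivial unipotent radical. To do so we construct finitely many $G$-varieties $Y_1,\dots,Y_m$. Each point $y\in Y_i$ carries a unipotent subgroup $N_y\subset G$ and an additive character $\chi_y$ of it. The Fourier transform of $M\in D(G)$ is the collection of twisted de Rham complexes
$$\mathcal F_i(M)(g,y)=\int_{n\in N_y}M(gn)\,e^{\chi_y(n)}\,[-2\dim N_y].$$
It takes values in explicit monoidal categories $\mathcal H_i\subset D(G\times Y_i)$. We prove the following.

* **Inversion** (3.2.1). The $\mathcal F_i$ are monoidal, and $D(G)$ has a semi-orthogonal decomposition into two-sided ideals equivalent to the $\mathcal H_i$. The inverse transformation is integration over $Y_i$. The pieces correspond to the strata of a partition of $\mathfrak g^*$, and their projectors are given by a Kirillov character formula.
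* **Topology** (3.3.1). The way the pieces are attached to one another recovers the Zariski topology of this partition.
* **Reduction** (4.2.1). If $G$ is affine, $\mathcal H_i$-modules are the same as crystals of categories on a stack with *reductive* stabilizers. Unlike in the unitary theory of real groups, no metaplectic cover occurs. For non-affine $G$ the stabilizers have trivial unipotent radical, and a $\mathbb G_a$-gerbe appears.
* **Solvable groups** (5.1.1), (5.2.1). If $G$ is connected, solvable and affine, $\mathcal H_i$ is an explicit category of kernels. It is Morita equivalent to the quasi-coherent sheaves on a stack $G_i^\natural$ of the kind found by Laumon. The two-sided ideals of $D(G)$ correspond bijectively to the sets of points of $G^\natural=\coprod G_i^\natural$.

For example, if $G$ is unipotent, $D(G)$ is glued from the "matrix algebras" $D(X_i\times\mathbb A^{d_i}\times\mathbb A^{d_i})$, where $X_i$ is a variety of coadjoint orbits of dimension $2d_i$.

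There are two limits. We say nothing new about a group that is already reductive; for that case see [BN], [BGO]. Also, the $\mathcal F_i(M)$ determine the graded pieces of a functorial filtration of $M$, but not the extension classes between them.

Section 1 fixes the formalism. Section 2 constructs the $Y_i$, and section 3 proves the inversion and topology theorems. Section 4 removes the remaining unipotent radicals. Section 5 treats solvable groups.

The model for these results is the orbit method of Kirillov [Ki], together with Brown's theorem on the dual topology [Br] and Duflo's reduction of unitary representation theory to reductive groups [Du]. The induction in section 2 is a variant of Duflo's, carried out in families. Idempotents attached to characters of subgroups and to coadjoint orbits were introduced by Boyarchenko and Drinfeld [BD], and extended to solvable groups by Deshpande [De]. They work with $\ell$-adic sheaves, and their object is the conjugation-equivariant category cut out by one minimal idempotent. Fourier transformation along a normal vector subgroup is a standard tool for group actions on categories; Beraldo [Be] iterates it for the mirabolic group. The categorical Weil representation is also known ([GH], [Me]). To our knowledge, the decomposition of the whole category $D(G)$, with its continuous parameters, is new even for general unipotent groups.

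## 1. Convolution categories: recollections

**(1.1)** Varieties are reduced, separated and of finite type over $k$. DG categories are presentable, and functors preserve colimits. For a monoidal DG category $\mathcal A$, we write $\mathrm{Mod}(\mathcal A)$ for the 2-category of its module categories.

Let $D(X)$ be the DG category of $\mathcal D$-modules on $X$. We use the inverse image $f^!$, the direct image $f_*$, and the tensor product with unit $\omega_X$. Base change, the projection formula and $D(X\times X')=D(X)\otimes D(X')$ hold without restriction, with all their coherences [GR]. We may therefore use the notation of functions: $M(\varphi(x))$ is $\varphi^!M$, products are tensor products, and $\int$ is a direct image. Along a bundle of affine spaces of dimension $r$ we put $\int^\circ=\int\,[-2r]$.

For a function $\varphi$, the exponential module $e^\varphi$ is normalized so that $e^0=\omega$ and $e^{\varphi+\psi}=e^\varphi e^\psi$.

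**LEMMA (1.1.1).** — *Let $E\to S$ be a torsor under a vector bundle, and let $\varphi$ be a function on $E$ which is affine on the fibres. Let $i:S_0\to S$ be the closed subvariety over which $\varphi$ is constant on the fibres, with value $\varphi_0$. Then $\int^\circ e^\varphi\cong i_*e^{\varphi_0}$.*

*Proof.* Locally over $S-S_0$, the function $\varphi$ is one of the fibre coordinates. The de Rham cohomology of $e^x$ on $\mathbb A^1$ vanishes, so the integral is supported on $S_0$. Base change computes it there. ∎

**(1.2)** If $Y$ is a $G$-variety, $D(G\times Y)$ is monoidal for the convolution
$$(K*L)(g,y)=\int_{g_1g_2=g}K(g_1,g_2y)\,L(g_2,y).$$
Let $p:Y'\to Y$ be equivariant, and write $p$ also for $\mathrm{id}_G\times p$. Then $p^!$ is monoidal, and $p_*$ is a functor of $D(G\times Y)$-bimodules. A *$G$-category* is a $D(G)$-module.

For an algebraic stack $\mathcal Y$ of finite type, let $\mathrm{Cat}(\mathcal Y)$ be the 2-category of crystals of categories on $\mathcal Y$, that is, sheaves of categories on $\mathcal Y_{\rm dR}$. By [Ga], it satisfies smooth descent and equals $\mathrm{Mod}(D(S))$ for a scheme $S$. Consequently
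$$\mathrm{Cat}([Y/G])=\mathrm{Mod}(D(G\times Y)),\qquad \mathrm{Cat}(B_SH)=\mathrm{Mod}(D(H)),$$
where $H$ is a smooth group scheme over $S$ and $D(H)$ has the fibrewise convolution.

**(1.3)** We say that a monoidal category $\mathcal A$ is *glued from* $\mathcal A_1,\mathcal A_2$ if we are given:

* monoidal functors $F_i:\mathcal A\to\mathcal A_i$ and fully faithful functors $F_i':\mathcal A_i\to\mathcal A$;
* adjunctions $F_1'\dashv F_1$ and $F_2\dashv F_2'$ of $\mathcal A$-bimodules, such that $F_1'F_1\to\mathrm{id}\to F_2'F_2$ is an exact triangle.

Iterating defines gluing from an ordered list $\mathcal A_1,\dots,\mathcal A_m$. The following properties are immediate for two pieces and pass to the iteration.

(a) Each $F'_i$ is a fully faithful bimodule functor, $F_iF'_i\cong\mathrm{id}$, and $F_jF'_i=0$ for $j\ne i$.

(b) $\mathrm{RHom}(F'_iK,F'_jL)=0$ for $i<j$.

(c) The identity functor has a finite filtration with successive quotients $F'_1F_1,\dots,F'_mF_m$.

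(d) $\mathcal A_i$ is the quotient of $\mathcal A$ by the ideal $\ker F_i$. Hence $\mathrm{Mod}(\mathcal A_i)\to\mathrm{Mod}(\mathcal A)$ is fully faithful.

(e) Every $\mathcal A$-module $C$ has a functorial semi-orthogonal decomposition into the submodules $C_i=\mathcal A_i\otimes_{\mathcal A}C$. This follows by tensoring the adjunctions with $C$.

## 2. A partition of the dual of the Lie algebra

**(2.1)** The group $G$ need not be affine or connected. Let $G_{\rm aff}$ be its largest connected affine subgroup. An element of $\mathfrak g$ is *nilpotent* if it lies in $\mathrm{Lie}(G_{\rm aff})$ and is nilpotent in a faithful representation of $G_{\rm aff}$.

The exponential identifies the nilpotent cone with a closed subvariety of $G$. It identifies Lie subalgebras consisting of nilpotent elements with unipotent subgroups, all of which are connected. We write $G_y$ for the stabilizer of a point $y$, and $\mathfrak g_y$ for its Lie algebra.

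**DEFINITION (2.1.1).** — *A* family *is a $G$-variety $Y$ together with:*

* *a $G$-stable subbundle $\mathfrak n\subset\mathfrak g\times Y$ of constant rank, each $\mathfrak n_y$ being a subalgebra of $\mathfrak g_y$ consisting of nilpotent elements;*
* *a $G$-invariant section $\chi$ of $\mathfrak n^*$ such that $\chi_y$ vanishes on $[\mathfrak n_y,\mathfrak n_y]$.*

Put $N=\exp\mathfrak n\subset G\times Y$, and regard $\chi$ also as a homomorphism $N\to\mathbb G_a$. By invariance, $\mathfrak n_y$ is an ideal of $\mathfrak g_y$ and $\chi_y([\mathfrak g_y,\mathfrak n_y])=0$. The affine spaces
$$\Sigma_y=\{f\in\mathfrak g^*: f|_{\mathfrak n_y}=\chi_y\}$$
form a bundle $\Sigma(Y)\to Y$, which maps equivariantly to $\mathfrak g^*$.

We use two operations on families.

*Cutting.* For a closed $G$-stable subvariety $Z\subset Y$, replace $Y$ by the ordered pair $(Z,\,Y-Z)$.

*Extension.* Let $\mathfrak n'\supset\mathfrak n$ be a $G$-stable subbundle of constant rank. Suppose its fibres are subalgebras of $\mathfrak g_y$ consisting of nilpotent elements, and that
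$$[\mathfrak n'_y,\mathfrak n'_y]\subset\ker\chi_y .$$
Let $Y'$ be the variety of pairs $(y,\chi')$, where $\chi'$ is a linear form on $\mathfrak n'_y$ extending $\chi_y$. It is a torsor over $Y$ under $(\mathfrak n'/\mathfrak n)^*$. Each $\chi'$ is a character of $N'_y$, so $N'_y$ fixes $(y,\chi')$. Thus $Y'$ is a family, and we replace $Y$ by it. The natural map $\Sigma(Y')\to\Sigma(Y)$ is an isomorphism.

**DEFINITION (2.1.2).** — *A* complete system *is an ordered list of families $Y_1,\dots,Y_m$ obtained by finitely many such operations from the family $Y=\mathrm{Spec}\,k$, $\mathfrak n=0$.*

By induction, the $\Sigma_i=\Sigma(Y_i)$ are locally closed subvarieties which partition $\mathfrak g^*$, and each union $\Sigma_1\cup\dots\cup\Sigma_i$ is closed. In particular every $f\in\mathfrak g^*$ lies in exactly one $\Sigma_y$. These affine spaces satisfy a form of Pukanszky's condition.

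**LEMMA (2.1.3).** — *If $y$ is a point of a complete system and $f\in\Sigma_y$, then $f+\mathfrak g_y^\perp\subset N_y\cdot f$.*

*Proof.* This holds initially and is unaffected by cutting. Consider a point $y'$ of an extension, lying over $y$. Let $f\in\Sigma_{y'}$ and $f_1\in f+\mathfrak g_{y'}^\perp$. We have
$$\mathfrak g_{y'}=\{x\in\mathfrak g_y: f([x,\mathfrak n'_y])=0\}.$$
So there is $a\in\mathfrak n'_y$ with $f_1(x)=f(x)+f([x,a])$ for all $x\in\mathfrak g_y$. Since $[x,a]\in\mathfrak n'_y$ and $f$ kills $[\mathfrak n'_y,\mathfrak n'_y]$, the right side equals $(\exp(a)f)(x)$. By induction,
$$f_1\in\exp(a)f+\mathfrak g_y^\perp\subset N_y\exp(a)f\subset N'_yf.\qquad∎$$

**(2.2)** Let $U_y$ be the unipotent radical of $G_y$, let $\mathfrak u_y$ be its Lie algebra, and put $R_y=G_y/U_y$. We have $N_y\subset U_y$. The nilpotent Lie algebra
$$\mathfrak h_y=(\mathfrak u_y\oplus k)/\{(x,-\chi_y(x)):x\in\mathfrak n_y\}$$
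is a central extension of $V_y=\mathfrak u_y/\mathfrak n_y$ by $k$.

A family is *terminal* if $Y$ is smooth, the $\mathfrak g_y$ and the $\mathfrak u_y$ form subbundles of constant rank, and each $\mathfrak h_y$ is a Heisenberg algebra. The last condition means that $V_y$ is commutative and that $\chi_y([\ ,\ ])$ is non-degenerate on it. We allow $V_y=0$.

**PROPOSITION (2.2.1).** — *There is a complete system of terminal families.*

*Proof.* Consider a point $y$ of any family, and write $\mathfrak h=\mathfrak h_y$. Let $\mathfrak z_2$ be the second term of the upper central series of $\mathfrak h$, and let $\mathfrak a$ be the centre of $\mathfrak z_2$. It contains the centre of $\mathfrak h$. Let $\mathfrak n'_y\subset\mathfrak u_y$ be the inverse image of $\mathfrak a/k$. Since $\mathfrak a$ is commutative, $[\mathfrak n'_y,\mathfrak n'_y]\subset\ker\chi_y$.

If $\mathfrak n'_y=\mathfrak n_y$, then $\mathfrak h$ is Heisenberg (compare [Di], 4.6.2). Indeed, $\mathfrak a=k$ in that case, so $\mathfrak h$ has centre $k$ and $\mathfrak z_2$ is Heisenberg. Every $x\in\mathfrak h$ defines a linear form $[x,\cdot\,]$ on $\mathfrak z_2/k$, and this form is represented by an element of $\mathfrak z_2$. Hence $\mathfrak h=\mathfrak z_2+\mathfrak c$, where $\mathfrak c$ is the centralizer of $\mathfrak z_2$. The ideal $\mathfrak c/k$ of the nilpotent algebra $\mathfrak h/k$ meets its centre $\mathfrak z_2/k$ trivially, so it is zero.

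The maps $y\mapsto\mathfrak g_y,\mathfrak u_y,\mathfrak n'_y$ from $Y$ to Grassmannians are equivariant. They are defined by first order formulas, since $\mathfrak u_y$ is the largest ideal of $\mathfrak g_y$ consisting of nilpotent elements. Their graphs are therefore constructible. In characteristic zero it follows that they are morphisms, with values of constant dimension, on a non-empty smooth $G$-stable open subset $Y^\circ$.

Cut $Y$ into $Y-Y^\circ$ and $Y^\circ$. If $\mathfrak n'=\mathfrak n$ on $Y^\circ$, this family is terminal. Otherwise extend it by $\mathfrak n'$. We conclude by descending induction on the rank of $\mathfrak n$ and, for a fixed rank, by noetherian induction on $Y$. ∎

In this construction, the subspace $\Sigma_y$ through a given $f$ and the data $(G_y,N_y,\chi_y)$ depend only on $f$. The only choices are in grouping the points $y$ into varieties.

The next statement is the counterpart of Duflo's parametrization of coadjoint orbits ([Du], Ch. I).

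**PROPOSITION (2.2.2).** — *Let $G$ be affine, and let $y$ be a point of a terminal family in a complete system. The coadjoint orbits of $G$ which meet $\Sigma_y$ correspond bijectively to the coadjoint orbits of the reductive group $R_y$.*

*Proof.* They correspond to the $G_y$-orbits in $\Sigma_y$. By (2.1.3), these correspond to the $G_y$-orbits of linear forms on $\mathfrak g_y$ which extend $\chi_y$.

By the Heisenberg condition, $U_y$ acts transitively, with stabilizer $N_y$, on the affine space of extensions of $\chi_y$ to $\mathfrak u_y$. A Levi subgroup $R\cong R_y$ of $G_y$ fixes one such extension $h_0$, whose stabilizer is then $RN_y$. Restriction identifies the extensions of $h_0$ to $\mathfrak g_y$ with $\mathrm{Lie}(R)^*$, and $N_y$ acts trivially on them. ∎

## 3. The Fourier transformation

**(3.1)** Let $Y$ be a family, with $\mathfrak n$ of rank $r$. Let $\mathcal H_Y\subset D(G\times Y)$ be the category of objects satisfying the equivariance condition
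$$K(gn,y)\cong K(g,y)\,e^{-\chi_y(n)}\qquad(n\in N_y).$$
It is a full subcategory, and the right adjoint of its inclusion is
$$K\longmapsto\int^\circ_{n\in N_y}K(gn,y)\,e^{\chi_y(n)} .$$
To see this, work locally on $(G\times Y)/N$ and multiply by $e^\chi$. The inclusion then becomes inverse image along a bundle of affine spaces.

The right adjoint is $K\mapsto K*\varepsilon_Y$, where $\varepsilon_Y$ is the direct image of $e^{-\chi}[-2r]$ under $N\to G\times Y$. Since $(N,\chi)$ is $G$-invariant, it is also $K\mapsto\varepsilon_Y*K$. Both its image and its kernel are therefore two-sided ideals.

Thus $\mathcal H_Y$ is the quotient of $D(G\times Y)$ by a two-sided ideal, and inherits a monoidal structure ([Lu], 2.2.1.9). Its product is convolution, its unit is $\varepsilon_Y$, and the functor $K\mapsto K*\varepsilon_Y$ is monoidal.

**PROPOSITION (3.1.1).** — (i) *If $Y$ is cut into $Z$ and $Y-Z$, then $\mathcal H_Y$ is glued from $\mathcal H_Z$ and $\mathcal H_{Y-Z}$, by inverse and direct images.*

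(ii) *If $p:Y'\to Y$ is an extension, the functor $\Phi(K)=p^!K*\varepsilon_{Y'}$ is a monoidal equivalence $\mathcal H_Y\to\mathcal H_{Y'}$, with quasi-inverse $p_*$.*

*Proof.* (i) Let $i$ and $j$ be the two inclusions. The triangle $i_*i^!\to\mathrm{id}\to j_*j^!$ glues $D(G\times Y)$ from $D(G\times Z)$ and $D(G\times(Y-Z))$. All four functors commute with convolution by $\varepsilon$, which gives the assertion.

(ii) We have $p^!\varepsilon_Y*\varepsilon_{Y'}\cong\varepsilon_{Y'}$. So the monoidal functor $\Phi:D(G\times Y)\to\mathcal H_{Y'}$ factors through the quotient $\mathcal H_Y$, and $p_*$ sends $\mathcal H_{Y'}$ into $\mathcal H_Y$.

For $n\in N'_y$, the affine function $\chi'\mapsto\chi'(n)$ on $p^{-1}(y)$ is constant exactly when $n\in N_y$. Its value is then $\chi_y(n)$. The fibres of $p$ have dimension $\mathrm{rk}\,\mathfrak n'-\mathrm{rk}\,\mathfrak n$, so (1.1.1) gives $p_*\varepsilon_{Y'}\cong\varepsilon_Y$. Hence, for $K\in\mathcal H_Y$,
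$$p_*\Phi(K)\cong K*\varepsilon_Y\cong K .$$

Conversely let $L\in\mathcal H_{Y'}$. By its equivariance,
$$\Phi(p_*L)(g,y')\cong\int_{y''\in p^{-1}(p(y'))}L(g,y'')\int^\circ_{n\in N'_{p(y')}}e^{\chi'_{y'}(n)-\chi'_{y''}(n)} .$$
By (1.1.1), the inner integral is the direct image of $\omega_{Y'}$ under the diagonal of $Y'\times_YY'$. So $\Phi(p_*L)\cong L$, functorially in $L$. ∎

**(3.2)** Fix a complete system. Put $\mathcal H_i=\mathcal H_{Y_i}$, and let $\mathrm{pr}:G\times Y_i\to G$ be the projection. The *Fourier transformation* and the *inverse transformation* are
$$\mathcal F_i:D(G)\to\mathcal H_i,\quad M\mapsto\mathrm{pr}^!M*\varepsilon_{Y_i},\qquad\qquad\mathcal F'_i=\mathrm{pr}_*:\mathcal H_i\to D(G).$$

For $K\in D(\mathfrak g^*)$, let
$$\widehat K(x)=\int^\circ_{f\in\mathfrak g^*}K(f)\,e^{-f(x)}$$
be its ordinary Fourier transform. Let $\omega_i\in D(\mathfrak g^*)$ be the direct image of $\omega_{\Sigma_i}$.

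**THEOREM (3.2.1).** — *Let $G$ be any algebraic group.*

(i) *The monoidal category $D(G)$ is glued from $\mathcal H_1,\dots,\mathcal H_m$ by the functors $\mathcal F_i$ and $\mathcal F'_i$. In particular $\mathcal F_i'$ is fully faithful, $\mathcal F_i\mathcal F'_i\cong\mathrm{id}$, and $\mathcal F_j\mathcal F'_i=0$ for $j\ne i$.*

(ii) *Every $M\in D(G)$ has a functorial finite filtration with successive quotients $\mathcal F'_i\mathcal F_i(M)$.*

(iii) *The complex $\widehat\omega_i$ is supported on the nilpotent cone, and*
$$\mathcal F'_i\mathcal F_i(M)\cong M*e_i,\qquad e_i=\exp_*\widehat\omega_i .$$

(iv) *$M$ is bounded holonomic if and only if all the $\mathcal F_i(M)$ are.*

*Proof.* For the initial family, $\mathcal H=D(G)$ and both transformations are the identity. Composing $\mathcal F$ and $\mathcal F'$ with the functors of (3.1.1) gives the functors $\mathcal F$ and $\mathcal F'$ of the new families. For an extension, this uses $p^!\varepsilon_Y*\varepsilon_{Y'}\cong\varepsilon_{Y'}$. So (i) follows by induction on the number of operations, and (ii) is (1.3)(c).

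The projection formula gives $\mathcal F'_i\mathcal F_i(M)\cong M*\mathrm{pr}_*\varepsilon_{Y_i}$. To compute $\widehat\omega_i$, integrate first along $\Sigma_i\to Y_i$. The fibres have dimension $\dim G-r$, where $r=\mathrm{rk}\,\mathfrak n$. The function $f\mapsto f(x)$ is constant on $\Sigma_y$ exactly when $x\in\mathfrak n_y$. By (1.1.1), $\widehat\omega_i$ is therefore the direct image of $e^{-\chi}[-2r]$ under $\mathfrak n\to\mathfrak g$. Its exponential is $\mathrm{pr}_*\varepsilon_{Y_i}$, which proves (iii).

Both transformations preserve bounded holonomic complexes, so (iv) follows from (ii). ∎

By (1.3)(e), every $G$-category $C$ has a semi-orthogonal decomposition into the $\mathcal H_i$-modules $C_i=\mathcal H_i\otimes_{D(G)}C$. For the $G$-categories coming from geometry, the components which occur are exactly those predicted by the orbit method.

**COROLLARY (3.2.2).** — *Let $Z$ be a smooth $G$-variety. Then $D(Z)_i\ne0$ if and only if $\Sigma_i$ meets the image of the moment map $T^*Z\to\mathfrak g^*$.*

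*Proof.* The category $D(Z)_i$ is the image of $\varepsilon_{Y_i}$ acting on
$$D(G\times Y_i)\otimes_{D(G)}D(Z)=D(Y_i\times Z).$$
This operator has a holonomic kernel on $Y_i\times Z\times Z$. Up to a shift, its fibre at $(y,z,z')$ is the integral of $e^{-\chi_y}$ over $\{n\in N_y:nz=z'\}$. That set is empty or a coset of $N_y\cap G_z$.

By (1.1.1), the kernel is non-zero exactly when $\chi_y$ vanishes on $\mathfrak n_y\cap\mathfrak g_z$ for some $y$ and $z$. This says that $\Sigma_y$ meets $\mathfrak g_z^\perp$, which is the image of $T_z^*Z$. ∎

**(3.3)** For $I\subset\{1,\dots,m\}$ with complement $I^c$, put
$$\Sigma_I=\bigcup_{i\in I}\Sigma_i,\qquad D(G)_I=\{M:\mathcal F_j(M)=0\text{ for all }j\in I^c\}.$$
The category $D(G)_I$ is a two-sided ideal. It contains the $e_i$ for $i\in I$, and $D(G)_I\cap D(G)_{I^c}=0$. After further cutting, every constructible $G$-stable union of spaces $\Sigma_y$ has the form $\Sigma_I$.

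**THEOREM (3.3.1).** — *The following are equivalent:*

(i) *$\Sigma_I$ is closed in $\mathfrak g^*$;*

(ii) *every $M\in D(G)$ lies in an exact triangle $M'\to M\to M''$ with $M'\in D(G)_I$ and $M''\in D(G)_{I^c}$.*

*When they hold, there are no non-zero morphisms from $D(G)_I$ to $D(G)_{I^c}$.*

*Proof.* Assume (i). Let $K'\to\omega_{\mathfrak g^*}\to K''$ be the triangle attached to $\Sigma_I$ and its open complement. Then $K'$ is a successive extension of the $\omega_i$ with $i\in I$, and $K''$ of those with $i\in I^c$. Fourier transformation and $\exp_*$ give a triangle
$$e'\to\delta_1\to e'',\qquad e'\in D(G)_I,\quad e''\in D(G)_{I^c}.\tag{$*$}$$
Convolving with $M$ proves (ii).

If $M\in D(G)_I$ and $L\in D(G)_{I^c}$, then $M*e''=0$ and $L*e'=0$. So any morphism $M\cong M*e'\to L$ factors through $L*e'=0$.

Now assume (ii). It provides a triangle $(*)$. For $i\in I$ we have $\mathcal F_i(e')\cong\mathcal F_i(\delta_1)$. By (3.2.1), $e'$ is then a successive extension of the $e_i$ with $i\in I$, and similarly $e''$ is a successive extension of the others. So $(*)$ is supported on the unipotent elements. It comes from a triangle $K'\to\omega_{\mathfrak g^*}\to K''$ in which $K'$ is a successive extension of the $\omega_i$ with $i\in I$, and $K''$ of the others.

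Suppose $\Sigma_I$ is not closed. Choose a smooth curve $B$, a point $b\in B$, and a map $B\to\mathfrak g^*$ which sends $B-\{b\}$ into a single $\Sigma_i$ with $i\in I$, and sends $b$ outside $\Sigma_I$. On $B$, the inverse image of $K''$ is supported at $b$, and that of $K'$ has zero fibre at $b$. We obtain a morphism $\omega_B\to\delta_b$ which is an isomorphism on fibres at $b$. This is impossible, since $\mathrm{Hom}(\omega_B,\delta_b)=\mathrm{Hom}(k[2],k)=0$. ∎

## 4. Reduction to reductive groups

**(4.1)** Let $\mathcal Y$ be an algebraic stack of finite type. Let $N$ be a closed subgroup of its inertia stack, smooth over $\mathcal Y$ with unipotent fibres, and let $\chi:N\to\mathbb G_a$ be a homomorphism.

For $C\in\mathrm{Cat}(\mathcal Y)$ and $S\to\mathcal Y$, the group scheme $N_S$ acts on $C_S$. We say that $N$ *acts through* $\chi$ if every object of every $C_S$ is $(N_S,\chi)$-equivariant, that is, if the counit of averaging against $\chi$ is an isomorphism. This condition is local for the smooth topology. It defines a full sub-2-category $\mathrm{Cat}(\mathcal Y;N,\chi)$. For a family $Y$, paragraph (3.1) gives
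$$\mathrm{Mod}(\mathcal H_Y)=\mathrm{Cat}([Y/G];N,\chi).$$

By [AOV], Theorem A.1, there is a rigidification $q:\mathcal Y\to\mathcal Y/\!\!/N$. It is a gerbe, and it divides each automorphism group by $N$.

**LEMMA (4.1.1).** — *Inverse image by $q$ is an equivalence $\mathrm{Cat}(\mathcal Y/\!\!/N)\to\mathrm{Cat}(\mathcal Y;N,0)$.*

*Proof.* By descent we may assume that $q$ is $B_SN\to S$. The target then consists of the modules over the category of $N$-equivariant objects of $D(N)$. Direct image identifies this monoidal category with $D(S)$. ∎

Let $V$ be a symplectic vector space, let $H$ be its Heisenberg group, and put $J=\mathrm{Sp}(V)\ltimes H$. The quotient $J/\mathbb G_a$ is the group of automorphisms of $H$ which are trivial on the centre.

The group $J$ acts on the Weyl algebra of $V$. The derivative of this action is inner, through the equivariant identification of $\mathrm{Lie}(J)$ with the elements of degree at most 2. Hence the category $\mathcal W$ of modules over the Weyl algebra is a $J$-category (see [Me], §3, for the action kernel). We choose signs so that the central $\mathbb G_a$ acts through $\mathrm{id}$.

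The following is the Stone–von Neumann theorem in the form we need.

**LEMMA (4.1.2).** — *Let $N\subset U$ be smooth unipotent group schemes over $S$, with $N$ normal in $U$. Let $U\to H_S$ be a homomorphism which restricts to $\chi:N\to\mathbb G_a$ and induces $U/N\cong V_S$. Then $C\mapsto C\otimes\mathcal W$ is an equivalence $\mathrm{Cat}(S)\to\mathrm{Cat}(B_SU;N,\chi)$.*

*Proof.* We may assume $S$ affine. The target consists of the modules over the monoidal category $\mathcal B$ of $(N,\chi)$-equivariant objects of $D(U)$. A section of $U\to V_S$ identifies the underlying category of $\mathcal B$ with $D(S\times V)$.

Write $V=L\oplus L^*$, so that $\mathcal W=D(L)$. The lift of $(a,b)\in V$ acts by $M(x)\mapsto e^{b(x)}M(x+a)$, up to the exponential of a function on $S\times V$. So the monoidal functor
$$\mathcal B\to D(S)\otimes\mathrm{End}(\mathcal W)=D(S\times L\times L)$$
is, up to a shift, a composite of three equivalences: multiplication by an exponential, Fourier transformation in $b$, and a linear change of variables.

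It remains to see that $\mathcal W$ gives a Morita equivalence between $\mathrm{Vect}$ and $\mathrm{End}(\mathcal W)=\mathcal W\otimes\mathcal W^\vee$. The evaluation
$$\mathcal W^\vee\otimes_{\mathrm{End}(\mathcal W)}\mathcal W\to\mathrm{Vect}$$
becomes an equivalence after tensoring with $\mathcal W$. Since $\mathrm{Vect}$ is a retract of $D(L)$, it is itself an equivalence. ∎

**(4.2)** Let $Y$ be a terminal family and put $\mathcal Y=[Y/G]$. The $U_y$ form a smooth subgroup $U$ of the inertia stack. The stack $\mathcal X=\mathcal Y/\!\!/U$ has stabilizers $R_y$.

**THEOREM (4.2.1).** — (i) *There are a canonical $\mathbb G_a$-gerbe $\widetilde{\mathcal X}\to\mathcal X$ and an equivalence*
$$\mathrm{Mod}(\mathcal H_Y)\cong\mathrm{Cat}(\widetilde{\mathcal X};\mathbb G_a,-\mathrm{id}).$$

(ii) *If $G$ is affine, there is a complete system of terminal families for which all these gerbes are trivial. For this system*
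$$\mathrm{Mod}(\mathcal H_i)\cong\mathrm{Cat}(\mathcal X_i),$$
*and the stacks $\mathcal X_i$ have reductive stabilizers.*

*Proof.* (i) Let $\mathsf H$ be the quotient of $U\times\mathbb G_a$ by the graph of $-\chi$. It is a group scheme over $\mathcal Y$ with Lie algebra $\mathfrak h$, and it is locally isomorphic to a fixed Heisenberg group $H$, compatibly with the centres. It therefore defines a map $\mathcal Y\to B(J/\mathbb G_a)$. Put
$$\widetilde{\mathcal Y}=\mathcal Y\times_{B(J/\mathbb G_a)}BJ .$$
This is a $\mathbb G_a$-gerbe over $\mathcal Y$. The inverse image of $\mathcal W\in\mathrm{Cat}(BJ)$ is an object of $\mathrm{Cat}(\widetilde{\mathcal Y})$, which we still call $\mathcal W$.

An object of $\widetilde{\mathcal Y}$ consists of an object $y$ of $\mathcal Y$, a $J$-torsor $P$, and an isomorphism $P\times^JH\cong\mathsf H_y$ which is the identity on centres. Its automorphisms are the pairs in $\mathrm{Aut}(y)\times\mathrm{Aut}(P)$ which induce the same automorphism of $\mathsf H_y$.

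Now $\mathrm{Aut}(P)$ contains $P\times^JH=\mathsf H_y$. If $\bar u\in\mathsf H_y$ is the image of $u\in U_y$, then $(u,\bar u)$ is such a pair. This embeds $U$ in the inertia stack of $\widetilde{\mathcal Y}$, and the image meets the central $\mathbb G_a$ trivially. Hence $\widetilde{\mathcal X}=\widetilde{\mathcal Y}/\!\!/U$ is a $\mathbb G_a$-gerbe over $\mathcal X$.

Let $q:\widetilde{\mathcal Y}\to\widetilde{\mathcal X}$ be the projection, and consider
$$\mathrm{Cat}(\widetilde{\mathcal X})\to\mathrm{Cat}(\widetilde{\mathcal Y};N,\chi),\qquad C\mapsto q^*C\otimes\mathcal W .$$
Both sides satisfy smooth descent over $\widetilde{\mathcal X}$. Locally, $q$ is $B_SU\to S$, the torsor $P$ is trivial, and $B_SU\to BJ$ is induced by $u\mapsto\bar u$. So this functor is an equivalence by (4.1.2).

The central $\mathbb G_a$ acts on $\mathcal W$ through $\mathrm{id}$, and $\mathrm{Vect}$ is a retract of the category $\mathcal W$. So $\mathbb G_a$ acts trivially on $q^*C\otimes\mathcal W$ exactly when it acts on $C$ through $-\mathrm{id}$. By (4.1.1), the objects of $\mathrm{Cat}(\widetilde{\mathcal Y};N,\chi)$ with trivial $\mathbb G_a$-action form $\mathrm{Cat}(\mathcal Y;N,\chi)=\mathrm{Mod}(\mathcal H_Y)$. This proves (i).

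(ii) By generic flatness of the inertia, a dense open substack of $\mathcal X$ is a gerbe over a scheme $X$ ([St], Tag 06QJ). Let $K$ be the function field of a component of $X$. Over $\overline K$, the gerbe $\mathcal X_K$ becomes the classifying stack of a reductive group. Therefore $H^2(\mathcal X_K,\mathcal O)=0$.

So the class of $\widetilde{\mathcal X}$ vanishes over a non-empty $G$-stable open subset of $Y$. The restriction of a terminal family to a smooth $G$-stable subvariety is terminal. By noetherian induction, we can thus cut the system of (2.2.1) until all the gerbes are trivial. Finally, twisting by the character $\mathrm{id}$ and applying (4.1.1) gives
$$\mathrm{Cat}(\mathcal X\times B\mathbb G_a;\mathbb G_a,-\mathrm{id})\cong\mathrm{Cat}(\mathcal X).\qquad∎$$

**EXAMPLES (4.2.2).** — (i) For $G=\mathrm{GL}_n\ltimes\mathbb A^n$ there are $n+1$ pieces. They are Morita equivalent to $D(\mathrm{GL}_j)$ for $j=n,\dots,0$. This is the Bernstein–Zelevinsky filtration.

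(ii) For $G=J$, let $\Sigma$ be the open set of forms which are non-zero on the centre. The $J$-categories over $\Sigma$ are the crystals of $\mathrm{Sp}(V)$-categories on $\mathbb A^1-\{0\}$.

(iii) Let $G$ be the universal extension of a non-zero abelian variety $A$ by a vector group $E$. Then $Y=E^*$ and $R_y=A$. The stabilizers of $\widetilde{\mathcal X}$ run through the extensions of $A$ by $\mathbb G_a$, so the gerbe cannot be omitted for non-affine groups. These stabilizers are commutative, and Laumon's transformation applies to them.

## 5. The dual of a solvable group

**(5.1)** From now on $G=T\ltimes G_u$ is connected, solvable and affine, with maximal torus $T$ and unipotent radical $G_u$.

Let $R\subset T$ be a closed subgroup, with Lie algebra $\mathfrak r$ and character group $\Lambda$. The group $\Lambda$ acts on $\mathfrak r^*$ by translation through the differentials of characters. Put $R^\natural=[\mathfrak r^*/\Lambda]$. The ring of differential operators on $R$ is $\mathrm{Sym}(\mathfrak r)\rtimes\Lambda$. This gives the Mellin transformation
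$$(D(R),*)\cong(\mathrm{QCoh}(R^\natural),\otimes);$$
see [La], (6.3.2)(vi), for the case of a torus.

**THEOREM (5.1.1).** — *There are a complete system, smooth affine varieties $X_i$, integers $d_i\geq0$ and closed subgroups $R_i\subset T$ with the following properties.*

(i) *There are monoidal equivalences*
$$\mathcal H_i\cong D\bigl(X_i\times(\mathbb A^{d_i}\times\mathbb A^{d_i})\times(T\times T)/R_i\bigr),$$
*where the product on the right is composition of kernels over $X_i$.*

(ii) *$\mathcal H_i$ is Morita equivalent to $(\mathrm{QCoh}(G_i^\natural),\otimes)$, where $G_i^\natural=X_{i,\rm dR}\times R_i^\natural$.*

(iii) *The coadjoint orbits in $\Sigma_i$ correspond bijectively to the $k$-points of $X_i\times\mathfrak r_i^*$.*

*Proof.* We first describe the generic stabilizer of an irreducible $G$-variety $Y$. By Rosenlicht [Ro], a dense $G$-stable open subset has a geometric quotient $X$. Its fibre over $K=k(X)$ is homogeneous under $G_K$, and it has a $K$-point because $G$ is connected solvable.

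Let $S$ be the stabilizer of this point. Its unipotent radical is $U=S\cap G_{u,K}$. Its image in $T_K$ is $R_K$ for a subgroup $R\subset T$ defined over $k$. Since $R_K$ is linearly reductive, $S\to R_K$ has a section, and this section is conjugate under $G_u(K)$ to the inclusion $R_K\subset T_K$. After changing the point we therefore have
$$Y_K=G_K/S,\qquad S=R_K\ltimes U .$$

*First step.* Start with terminal families, cut into irreducible ones. At the point just chosen, the symplectic space $\mathfrak u/\mathfrak n$ is a sum of weight spaces of $R$, and $U$ acts trivially on it. It has an $S$-stable Lagrangian. To obtain one, take one weight space from each pair of distinct opposite weights, and any Lagrangian in each remaining weight space.

The inverse image $\mathfrak n'$ of this Lagrangian spreads to a $G$-stable subbundle over a dense $G$-stable open subset of $Y$. It satisfies $[\mathfrak n',\mathfrak n']\subset\ker\chi$, so we may extend by it. Since $\mathfrak n'_y/\mathfrak n_y$ is Lagrangian, the stabilizer in $U_y$ of any extension of $\chi_y$ is $N'_y$. By noetherian induction we obtain a complete system in which
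$$N_y=G_y\cap G_u\quad\text{for all }y.$$

*Second step.* Let $Y$ be an irreducible family with this property. By noetherian induction again, it suffices to treat a dense $G$-stable open subset. We now have $S=R_K\ltimes N$, where $N$ denotes the group at the chosen point.

Choose an $R$-stable chain of subalgebras
$$\mathfrak n=\mathfrak n_0\subset\dots\subset\mathfrak n_d=\mathrm{Lie}(G_u)\otimes K,$$
each an ideal of codimension one in the next. This is possible because a proper subalgebra of a nilpotent algebra is smaller than its normalizer. Choose weight vectors $x_j\in\mathfrak n_j-\mathfrak n_{j-1}$, of weights $\lambda_j$. The map
$$(t,a)\mapsto t\exp(a_dx_d)\cdots\exp(a_1x_1)N$$
identifies $T_K\times\mathbb A^d_K$ with $G_K/N$. On the right, $\rho\in R$ acts by $t\mapsto t\rho$ and $a_j\mapsto\lambda_j(\rho)^{-1}a_j$. Extend each $\lambda_j$ to $T$, and replace $a_j$ by $\lambda_j(t)a_j$. Then $R$ acts only on the factor $T$.

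Spread these data out over a smooth affine open subset of $X$, again called $X$. We obtain a section $\sigma:X\to Y$, with stabilizer $S=R\ltimes N_\sigma$, and isomorphisms
$$P:=(G\times X)/N_\sigma\cong X\times T\times\mathbb A^d,\qquad Y\cong P/R .$$
In particular $Y$ is affine.

Extend $\chi$ to a homomorphism $S\to\mathbb G_a$ which is trivial on $R$. The associated $\mathbb G_a$-torsor on $Y$ is trivial. So there is a function $\psi$ on $G\times X$ with $\psi(gs,x)=\psi(g,x)+\chi(s)$ for $s\in S_x$. The formula
$$\varphi(g,h\sigma(x))=\psi(gh,x)-\psi(h,x)$$
defines a homomorphism from the groupoid $G\times Y$ to $\mathbb G_a$, which equals $\chi_y$ on each $N_y$. Multiplication by $e^\varphi$ is then a monoidal equivalence from $\mathcal H_Y$ to the same category formed with $\chi=0$.

Direct image identifies the latter, monoidally, with the $\mathcal D$-modules on the quotient of the groupoid $G\times Y$ by the groups $N_y$. The map $(g,pR)\mapsto(gp,p)$ identifies this quotient with $(P\times_XP)/R$. This proves (i).

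The groupoid $(P\times_XP)/R$ is the action groupoid of $T\times\mathbb G_a^d$ on $X\times T/R\times\mathbb A^d$. Its quotient stack is $X\times BR$. By (1.2),
$$\mathrm{Mod}(\mathcal H_Y)\cong\mathrm{Cat}(X\times BR)=\mathrm{Mod}(D(X)\otimes D(R)),$$
and the Mellin transformation gives (ii). Finally $Y$ is terminal, with $R_y=R$, so (iii) follows from (2.2.2). ∎

**(5.2)** By an *ideal* we now mean a two-sided ideal which is a localizing subcategory generated by a set of objects. Let $|G^\natural|$ be the disjoint union, over $i$, of the sets of $\Lambda_i$-orbits of scheme-theoretic points of $X_i\times\mathfrak r_i^*$.

**THEOREM (5.2.1).** — *The ideals of $D(G)$ correspond bijectively to the subsets of $|G^\natural|$, compatibly with inclusion.*

In particular $|G^\natural|$ is the set of minimal non-zero ideals of $D(G)$, so it does not depend on any choice.

*Proof.* An ideal $\mathcal I$ contains $M$ if and only if it contains all the $M*e_i=\mathcal F'_i\mathcal F_i(M)$. It therefore determines ideals $\mathcal I_i=\{K:\mathcal F'_iK\in\mathcal I\}$ of the $\mathcal H_i$, and
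$$\mathcal I=\{M:\mathcal F_i(M)\in\mathcal I_i\text{ for all }i\}.$$
By (3.2.1)(i), every collection $(\mathcal I_i)$ arises in this way.

The ideals of a monoidal category are the full sub-bimodules of its regular bimodule. A Morita equivalence induces an equivalence between the 2-categories of bimodules, which preserves the regular bimodule and the fully faithful morphisms. By (5.1.1)(ii), it remains to classify the ideals of
$$\mathcal C=D(X)\otimes\mathrm{QCoh}([\mathfrak r^*/\Lambda]).$$

Put $Z=X\times\mathfrak r^*$, and use left $\mathcal D$-modules on $X$. The forgetful functor $o:\mathcal C\to\mathrm{QCoh}(Z)$ is monoidal and conservative. Its left adjoint is
$$\mathrm{ind}(E)=\bigoplus_{\lambda\in\Lambda}\mathcal D_X\otimes_{\mathcal O_X}\lambda^*E,$$
and it satisfies the projection formula $M\otimes\mathrm{ind}(E)\cong\mathrm{ind}(o(M)\otimes E)$ (compare [La], (3.1.4)). Define the $\Lambda$-stable set
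$$\mathrm{supp}\,M=\{z\in Z:o(M)\otimes\kappa(z)\ne0\}.$$

The residue fields $\kappa(z)$ generate $\mathrm{QCoh}(Z)$ as a localizing subcategory [Ne]. Since $o$ is conservative, the $\mathrm{ind}\,\kappa(z)$ generate $\mathcal C$. The ideal generated by $M$ is therefore generated by the $M\otimes\mathrm{ind}\,\kappa(z)$.

By the projection formula, $M\otimes\mathrm{ind}\,\kappa(z)$ is a direct sum of shifts of $\mathrm{ind}\,\kappa(z)$, and it is non-zero exactly when $z\in\mathrm{supp}\,M$. So every ideal is generated by the $\mathrm{ind}\,\kappa(z)$, for $z$ in the union of the supports of its objects.

Finally, the order filtration on $\mathcal D_X$ gives $o(\mathrm{ind}\,\kappa(z))$ an exhaustive filtration whose quotients are sums of residue fields at points of $\Lambda z$. Its support is thus a non-empty $\Lambda$-stable subset of $\Lambda z$, so it equals $\Lambda z$. Hence $\Theta\mapsto\{M:\mathrm{supp}\,M\subset\Theta\}$ is a bijection from the $\Lambda$-stable subsets of $Z$ to the ideals of $\mathcal C$. ∎

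**COROLLARY (5.2.2).** — *Let $G$ be unipotent.*

(i) *$D(G)$ is glued from the categories of kernels $D(X_i\times\mathbb A^{d_i}\times\mathbb A^{d_i})$. The fibres of $\Sigma_i\to X_i$ are the coadjoint orbits in $\Sigma_i$, and they have dimension $2d_i$.*

(ii) *The ideals of $D(G)$ correspond to the sets of irreducible closed $G$-stable subvarieties of $\mathfrak g^*$. A constructible $G$-stable subset is closed exactly when its ideal and that of its complement form, in this order, a semi-orthogonal decomposition.*

(iii) *For each coadjoint orbit $\Omega$, of dimension $2d$, there is a $G$-category $\pi_\Omega$ with underlying category $D(\mathbb A^d)$, such that $E\mapsto\pi_\Omega\otimes E$ is an equivalence from DG categories to $G$-categories supported on $\Omega$.*

*Proof.* Here $T=1$. The fibres of $\Sigma_i\to X_i$ are single orbits by (2.2.2). Both $\Sigma_i\to Y_i$ and $Y_i\to X_i$ have relative dimension $d_i$, which proves (i).

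The scheme-theoretic points of $X_i$ therefore correspond to the irreducible closed $G$-stable subvarieties of $\Sigma_i$. Also, every $G$-stable subset of $\mathfrak g^*$ is a union of spaces $\Sigma_y$. So (ii) follows from (5.2.1) and (3.3.1).

For (iii), cut the system so that $\Omega$ is one of the $\Sigma_i$. Being supported on $\Omega$ then means being an $\mathcal H_i$-module. The variety $X_i$ is a point, so $\mathcal H_i\cong\mathrm{End}(D(\mathbb A^d))$. The Morita equivalence at the end of the proof of (4.1.2) gives the assertion. ∎
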